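\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\sExt}{\widehat{\operatorname{Ext}}{}}
\newcommand{\wH}{\widetilde H}
\newcommand{\wW}{\widetilde{\mathcal W}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
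\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title[Symmetric squares and derived Torelli]{Symmetric Squares and a Derived Torelli Theorem\\ for Debarre--Voisin K3 Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth hyperplane section of $\Gr(3,10)$, with Kuznetsov component $\Ku(X)$ and Debarre--Voisin fourfold $M$. Akazawa proved that the projected incidence family induces a Hodge isometry $v^\perp\simeq H^2(M,\Z)$. We lift this statement from lattices to categories. For every smooth $X$ we prove that
\[
 \Db(M)\simeq\Sym^2\Ku(X),
\]
as Galkin predicted, that the functor underlying the Mukai homomorphism is a $\PP^1$-functor, and that the unpolarized variety $M$ determines $\Ku(X)$. We also prove a derived Torelli theorem: $\Ku(X)$ is Fourier--Mukai equivalent to the K3 category of a cubic fourfold, of a Gushel--Mukai fourfold, or of a twisted K3 surface if and only if the two Mukai lattices are Hodge isometric. For two Debarre--Voisin categories the same holds outside a countable set of periods.
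\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Geometric setting and main results}

Fix a complex vector space $V$ of dimension ten and a nonzero trivector $\sigma\in\bigwedge^3V^\vee$. The subspaces on which $\sigma$ vanishes form subschemes
\[
 X\subset\Gr(3,V),\qquad M\subset\Gr(6,V).
\]
Our standing hypothesis is that $X$ is smooth. Equivalently, $M$ is smooth of dimension four \cite[Lemma~2.1]{BS21}. In that case $M$ is a hyperk\"ahler variety of $\mathrm{K3}^{[2]}$-type \cite{DV10}. We write $q$ for its Beauville--Bogomolov form and $h$ for its Pl\"ucker class.

Let $\pr\colon\Db(X)\to\Ku(X)$ be the projection to the Kuznetsov component. Akazawa \cite{Aka26} considers the objects
\[
 E_U\coloneqq\pr\bigl(\cO_{\Gr(3,U)}(3)\bigr),\qquad U\in M,
\]
which are the fibers of a perfect complex $\cE$ on $X\times M$. Taking relative morphisms out of $\cE$ defines a functor
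\[
 \Phi\colon\Ku(X)\to\Db(M),\qquad \Phi(A)|_U=\RHom(E_U,A).
\]
On topological $K$-theory, $\Theta\coloneqq c_1\circ\Phi$ is the Mukai homomorphism. The main theorem of \cite{Aka26} says that $v=[E_U]$ has square $2$ in the Mukai lattice $\wH(\Ku(X),\Z)$, and that
\begin{equation}\label{eq:akazawa}
 \Theta\colon v^\perp\xrightarrow{\ \sim\ }H^2(M,\Z)
\end{equation}
is a Hodge isometry. Our first result is the categorical form of this theorem.

\begin{thm}\label{thm:main}
For every smooth $X$ the following hold.
\begin{enumerate}
\item There is a Fourier--Mukai equivalence
\[
 \Db(M)\xrightarrow{\ \sim\ }\Sym^2\Ku(X)\coloneqq\bigl(\Ku(X)\boxtimes\Ku(X)\bigr)^{\mathfrak S_2}
\]
which takes the ideal sheaf of each point $U\in M$ to $E_U\boxtimes E_U$.
\item The right adjoint $\Phi^R$ satisfies $\Phi^R\Phi\simeq\id\oplus\id[-2]$. In particular,
\[
 \Ext^i_M(\Phi A,\Phi B)\simeq\Ext^i(A,B)\oplus\Ext^{i-2}(A,B)\qquad\text{for }A,B\in\Ku(X).
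\]
\item Let $X'$, $M'$, $\cE'$ be associated with a second trivector, with $X'$ smooth. For every isomorphism $f\colon M\to M'$, whether or not it respects the polarizations, there is a Fourier--Mukai equivalence $\Ku(X)\simeq\Ku(X')$ taking $E_U$ to $E'_{f(U)}$ for all $U$.
\end{enumerate}
\end{thm}

Our second result lifts Hodge isometries of Mukai lattices to equivalences. We call a K3 category \emph{classical} if it is the derived category of a twisted projective K3 surface, or the Kuznetsov component of a smooth cubic fourfold or of a smooth Gushel--Mukai fourfold. Let $\rho_v(x)=x-(x,v)v$ be the reflection in $v$. It reverses the orientation of positive four-spaces, so it accounts for the usual orientation ambiguity.

\begin{thm}\label{thm:torelli}
Let $X$ be smooth, let $\cA'$ be a classical K3 category, and let
\[
 \varphi\colon\wH(\Ku(X),\Z)\xrightarrow{\ \sim\ }\wH(\cA',\Z)
\]
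be a Hodge isometry. Then $\varphi$ or $\varphi\circ\rho_v$ is induced by a Fourier--Mukai equivalence $\Ku(X)\simeq\cA'$.
\end{thm}

Here are two special cases. For a very general trivector of discriminant $24$, the second theorem of \cite{Aka26} gives two Hodge isometries with the Mukai lattice of a twisted K3 surface $(S,\beta)$. They differ by $\rho_v$, so one of them comes from an equivalence $\Ku(X)\simeq\Db(S,\beta)$. Next, suppose that $M$ is birational to the variety of lines on a smooth cubic fourfold $Y$. The induced isometry of second cohomology groups extends to the Mukai lattices by the gluing lemma of \cite[Section~8]{Aka26}, and therefore $\Ku(X)\simeq\Ku(Y)$. Trivectors with associated cubic fourfolds are studied in \cite{BFFM25}.

For two trivectors we obtain slightly less.

\begin{thm}\label{thm:DVDV}
There is a countable set $\Sigma$ of Hodge isometry classes of Mukai lattices such that Theorem~\ref{thm:torelli} also holds for $\cA'=\Ku(X')$, where $X'$ is any smooth hyperplane section of $\Gr(3,10)$ whose Mukai lattice is not in $\Sigma$. In each member of $\Sigma$, the lattice of integral Hodge classes is anisotropic of rank $3$ or $4$.
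\end{thm}

We expect that one can take $\Sigma=\emptyset$, but we do not prove this.

\subsection{Symmetric squares, Torelli theorems, and related results}

Galkin \cite{Gal17} proposed that the Beauville--Donagi and Debarre--Voisin fourfolds are symmetric squares of K3 categories. Kemboi--Segal \cite{KS25} proved this for cubic fourfolds, and Bati--Luo--Thomas \cite{BLT26} found a geometric kernel in that case. Li Bassi \cite{LB26} treated four-dimensional moduli spaces of stable objects on Gushel--Mukai categories. His construction needs only the extension groups between the objects of the family, and it is the one we use in Section~\ref{sec:square}. The new input for Theorem~\ref{thm:main}(1) is the computation of these groups for the objects $E_U$. It combines a variant of Orlov's comparison theorem \cite{Orl09} with staircase complexes of the kind used by Fonarev \cite{Fon13}.

Part (2) says that $\Phi$ is a $\PP^1$-functor in the sense of Addington, who proved the corresponding statement for Hilbert squares of K3 surfaces and for varieties of lines \cite{Add16}. We derive it from part (1).

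The derived Torelli theorem for K3 surfaces is due to Mukai and Orlov, and to Huybrechts--Stellari in the twisted case. Cubic fourfolds are compared with twisted K3 surfaces in \cite{AT14,Huy17,BLM21}. The closest earlier result to Theorem~\ref{thm:torelli} is the theorem of Guo--Zhang \cite{GZ26} for a pair of cubic fourfolds. We follow their plan, which builds on the reconstruction method of Markman--Mehrotra \cite{MM15}: find a common moduli space, identify the two relative $\Ext$ sheaves on its square, and recover the categories from that sheaf. Guo--Zhang identify the sheaves by deforming both Bridgeland moduli spaces to moduli spaces of sheaves and applying the twistor rigidity theorem of \cite{MMV19}. Our argument for this step is different, and it needs no stability condition on $\Ku(X)$. We show that a conic bundle divisor in $M$ forces the category to be a twisted K3 surface and determines the family, and that such divisors occur densely in deformations.

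\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects the results we quote. In Section~\ref{sec:ext} we compute $\Ext^*(E_U,E_{U'})$. The next four sections use only this computation and the isometry \eqref{eq:akazawa}. Section~\ref{sec:family} describes the relative $\Ext$ complex, Section~\ref{sec:square} treats the symmetric square, and Section~\ref{sec:functor} treats the functor $\Phi$ and the reconstruction of the category. Conic bundle divisors are studied in Section~\ref{sec:conic}. Section~\ref{sec:compare} compares two families with the same base and completes the proof of Theorem~\ref{thm:main}. The Torelli theorems are proved in Section~\ref{sec:torelli}.

\section{Preliminaries}\label{sec:prelim}

\subsection{K3 categories}

We work over $\C$, and all functors are derived. By a \emph{K3 category} we mean an admissible subcategory $\cA\subset\Db(Y)$, with $Y$ smooth and projective, which has Serre functor $[2]$ and the Hochschild homology of a K3 surface, and whose Mukai lattice is even and unimodular of signature $(4,20)$. The Mukai lattice $\wH(\cA,\Z)$ is the topological $K$-group with the pairing $-\chi$ and its weight-two Hodge structure. For this, and for families of K3 categories, see \cite[Sections~5--6]{Per22}. Twisted K3 surfaces are included by means of Severi--Brauer varieties.

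Functors between such categories are of Fourier--Mukai type, and natural transformations are morphisms of kernels. Idempotents of kernels split, and the Krull--Schmidt theorem holds for kernels. Since $\mathrm{HH}^{<0}(\cA)=0$ and $\mathrm{HH}^0(\cA)=\C$, both $\cA$ and $\cA\boxtimes\cA$ are indecomposable. When the Serre functor is a shift, semiorthogonal decompositions are orthogonal. Hence a nonzero fully faithful Fourier--Mukai functor to $\cA$ is an equivalence.

We use the Bondal--Orlov criterion in the following form \cite[Theorem~1.1]{LP21}, \cite[Theorem~3.2.1]{Cal00}. Let $K_x$ be the images of the points of a smooth projective, possibly twisted, variety of dimension $n$ under a Fourier--Mukai functor. The functor is fully faithful if $\Hom(K_x,K_x)=\C$ and $\Ext^i(K_x,K_y)=0$ unless $x=y$ and $0\le i\le n$.

We call $E$ \emph{simple} if $\Hom(E,E)=\C$ and $\Ext^{<0}(E,E)=0$.

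\begin{thm}[{\cite[Theorem~1.4]{Per22}}]\label{thm:perry}
Consider a family of K3 categories over a smooth variety $T$, and a flat section $w$ of the Mukai lattices which is of Hodge type. The simple objects of class $w$ form a $\mathbb G_m$-gerbe over an algebraic space $\mathfrak M(w)$ which is smooth over $T$.
\end{thm}

\subsection{The Debarre--Voisin category}

Let $\mathcal U$ be the tautological bundle on $G=\Gr(3,V)$, and let $\mathcal B\subset\Db(G)$ be generated by the twelve bundles $\Sigma^\lambda\mathcal U^\vee$ with $\lambda_1\le4$, $\lambda_2\le2$, $\lambda_3=0$. By \cite{Fon13},
\begin{equation}\label{eq:fonarev}
 \RHom_G(\mathcal B(t),\mathcal B)=0\qquad(1\le t\le9).
\end{equation}
The category $\Ku(X)$ is the right orthogonal to the restrictions of $\mathcal B,\dots,\mathcal B(8)$, and $\pr$ is left adjoint to its inclusion. Its Serre functor is $[2]$ by \cite{Kuz19}.

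\begin{thm}[{\cite[Sections~1, 2 and 6]{Aka26}}]\label{thm:akazawa}
The lattice $\wH(\Ku(X),\Z)$ is unimodular of rank $24$, we have $v^2=2$, and \eqref{eq:akazawa} is a Hodge isometry. There is a Hodge class $s$ with $(v,s)=1$, $s^2=6$ and $\Theta(2s-v)=h$.
\end{thm}

The lattice is generated by $s$ and $v^\perp$, so it is even of signature $(4,20)$.

\subsection{Hyperk\"ahler fourfolds and stable objects}

In a lattice of $\mathrm{K3}^{[2]}$-type with a Hodge structure, a \emph{wall class} is an integral Hodge class of square $-2$, or of square $-10$ and divisibility $2$. The following facts hold for projective fourfolds of $\mathrm{K3}^{[2]}$-type.
\begin{itemize}
\item[(H1)] A Hodge isometry of second integral cohomology groups which takes an ample class to an ample class is induced by a unique isomorphism. See \cite[Theorem~1.3, Lemma~9.2]{Mar11}, and \cite{Bea83,HT13} for uniqueness.
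\item[(H2)] The ample cone is a component of the complement, in the positive cone, of the hyperplanes orthogonal to wall classes \cite[Theorem~5.1]{DM19}.
\end{itemize}

Now let $\cA$ be classical, with lattice of integral Hodge classes $N$. The real and imaginary parts of the central charge of a stability condition $\tau$ in the distinguished component span a plane in $N_\R$, the \emph{charge plane}. We only consider $\tau$ for which this plane is positive definite. We use the following results of \cite{HMS08,BM14a,BM14b}, \cite[Theorems~21.25, 29.1, 29.2]{BLM21} and \cite[Theorems~1.4, 1.5]{PPZ22}.
\begin{itemize}
\item[(S1)] Each positive definite plane in $N_\R$ orthogonal to no $(-2)$-class of $N$ is a charge plane.
\item[(S2)] Let $w\in N$ be primitive with $w^2\ge-2$, and let $\tau$ be $w$-generic. The moduli space $M_\tau(w)$ is a point if $w^2=-2$ and a K3 surface if $w^2=0$. If $w^2=2n-2>0$, it is a projective variety of $\mathrm{K3}^{[n]}$-type, and the Mukai homomorphism $w^\perp\to H^2(M_\tau(w),\Z)$ is a Hodge isometry. It takes the line of the charge plane orthogonal to $w$ to the line spanned by a real ample class.
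\end{itemize}
Finally, if the Mukai lattice of a K3 category contains a nonzero isotropic Hodge class and a positive definite plane of Hodge classes, then it is Hodge isometric to that of a twisted projective K3 surface \cite[Section~2]{Huy17}.

\section{Extensions between the projected objects}\label{sec:ext}

The purpose of this section is to prove the following.

\begin{prop}\label{prop:ext}
For $U,U'\in M$ we have $\Ext^{<0}(E_U,E_{U'})=0$. The space $\Hom(E_U,E_{U'})$ is $\C$ if $U=U'$, and zero otherwise.
\end{prop}

\subsection{Equivariant modules}

Let $W=\C^3$, and let $R=\Sym(W\otimes V^\vee)$ be the coordinate ring of $\Hom(W,V)$. All modules are finitely generated and $\mathrm{GL}(W)$-equivariant, and morphisms are equivariant. Write $A(1)=A\otimes\det W^\vee$. The trivector defines a map $R(-1)\to R$, with cokernel $\bar R$. Restriction to injective maps $W\to V$ gives functors $r\colon\Db(R)\to\Db(G)$ and $r\colon\Db(\bar R)\to\Db(X)$.

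For a dominant weight $\mu\in\Z^3$, put $|\mu|=\sum\mu_i$, $P_\mu=\Sigma^\mu W^\vee\otimes R$ and $\bar P_\mu=P_\mu\otimes_R\bar R$. Pieri's rule gives
\begin{equation}\label{eq:pieri}
 \Hom(P_\mu,P_\mu)=\C,\qquad \Hom(P_\mu,P_\nu)=0\ \text{ unless }\mu_i\le\nu_i\text{ for all }i.
\end{equation}
Each $A\in\Db(R)$ has a finite minimal resolution by the $P_\mu$. Let $m_\mu(A)$ be the graded multiplicity space of $P_\mu$ in it. This is an isotypic multiplicity space of $A\otimes_R\C$, so $m_\mu$ is an exact functor. The \emph{weights of $A$} are the $\mu$ with $m_\mu(A)\ne0$. For objects of $\Db(\bar R)$, weights are always taken over $R$.

For $A,B\in\Db(\bar R)$, the triangle $A(-1)[1]\to\bar R\otimes_RA\to A$ gives a long exact sequence
\begin{equation}\label{eq:les}
 \cdots\to\Ext^{n-2}_{\bar R}(A(-1),B)\to\Ext^n_{\bar R}(A,B)\to\Ext^n_R(A,B)\to\cdots.
\end{equation}
By \eqref{eq:pieri}, $\RHom_R(A(k),B)=0$ for $k\gg0$. We can therefore define
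\[
 \sExt^n(A,B)\coloneqq\Ext^{n+2k}_{\bar R}(A(k),B),\qquad k\gg0.
\]
This is cohomological in both variables. The group on the right vanishes for $k\ll0$, so
\begin{equation}\label{eq:bound}
 \dim\sExt^n(A,B)\le\sum_{k\in\Z}\dim\Ext^{n+2k}_R(A(k),B).
\end{equation}
Moreover, $\sExt^*$ vanishes if one argument is $\bar P_\mu$. Indeed, $\RHom_{\bar R}(\bar P_\mu,-)=\RHom_R(P_\mu,-)$ and $\RHom_{\bar R}(-,\bar P_\mu)=\RHom_R(-,P_\mu(-1))[1]$.

Call $\mu$ \emph{good} if $\mu_1-\mu_3\le4$, $\mu_2-\mu_3\le2$ and $0\le\mu_3\le9$.

\begin{lem}\label{lem:bridge}
If all weights of $A,B\in\Db(\bar R)$ are good, then
\[
 \Ext^n_X\bigl(\pr(rA(-1)),\pr(rB(-1))\bigr)\simeq\sExt^n(A,B).
\]
\end{lem}

\begin{proof}
By \eqref{eq:pieri}, the $\bar P_\mu$ with $\mu$ good and $\mu_3\ge1$ form an exceptional collection when ordered by $|\mu|$. Let $A',B'$ be the left mutations of $A,B$ through it. Then $\sExt^*(A,B)=\sExt^*(A',B')$. The weights of $\bar P_\mu$ are $\mu$ and $\mu-(1,1,1)$, so the weights of $A'$ are good. If $A'$ had a weight with $\mu_3\ge1$, then one with maximal $|\mu|$ would give $0=\RHom_R(P_\mu,A')=m_\mu(A')$, a contradiction. Thus all weights of $A'$, and likewise of $B'$, have $\mu_3=0$.

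It follows that the pushforward of $rA'$ to $G$ lies in $\mathcal B$. By \eqref{eq:fonarev}, $rA'(-1)\in\Ku(X)$. It differs from $rA(-1)$ by restrictions of objects of $\mathcal B,\dots,\mathcal B(8)$, so it equals $\pr(rA(-1))$. The same holds for $B'$.

For $k>0$ we have $\RHom_R(A'(k),B')=0$ by \eqref{eq:pieri}. Hence $\sExt^n(A',B')=\Ext^n_{\bar R}(A',B')$. For $k\le0$ we have
\[
 \RHom_R(A'(k),B')=\RHom_G(rA'(k),rB').
\]
Indeed, the bundles $\Sigma^\alpha\mathcal U^\vee$ involved have $\alpha_3\ge-4$, so they have no higher cohomology by Bott's theorem, and their sections extend to $\Hom(W,V)$ by Hartogs' theorem. Now compare \eqref{eq:les} with the same sequence for $X\subset G$. The five lemma and induction on $n$ give $\Ext^n_{\bar R}(A'(k),B')=\Ext^n_X(rA'(k),rB')$ for all $k\le0$.
\end{proof}

\subsection{Four staircase modules}

For $U\in M$, consider the object
\[
 K_U\coloneqq\cO_{\Hom(W,U)}(4)[-12]\in\Db(\bar R).
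\]
Then $E_U=\pr(rK_U(-1))[12]$. The Koszul resolution of $K_U$ has $\bigwedge^i(W^\vee\otimes V/U)\otimes R$ in degree $i$. Its weights are the $\mu$ with $4\ge\mu_1\ge\mu_2\ge\mu_3\ge0$, and $P_\mu$ sits in degree $|\mu|$. Exactly four of them are not good:
\[
 \beta^1=(4,4,0),\quad\beta^2=(4,3,0),\quad\beta^3=(3,3,0),\quad\beta^4=(4,4,1).
\]

\begin{lem}\label{lem:staircase}
For each $\beta\in\{\beta^1,\dots,\beta^4\}$ there is an $\bar R$-module $Q_\beta$ with these properties.
\begin{enumerate}
\item $P_\beta$ occurs once in the minimal resolution of $Q_\beta$, as its last term, in degree $-8$. All other weights are good, except that $P_{\beta^4}$ occurs in degree $-7$ when $\beta=\beta^1$.
\item If $\Hom(P_\nu,Q_\beta)\ne0$, then $\nu_1=\beta_3+8$ and $|\nu|\le|\beta|+10$.
\item If $\RHom_R(Q_\beta,P_\nu)\ne0$, then $\nu_1\ge\beta_1$, $\nu_2\ge\beta_2$ and $\nu_3=\beta_3$. Moreover, $\RHom_R(Q_\beta,P_\beta)=\C[-8]$.
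\end{enumerate}
\end{lem}

\begin{proof}
On the plane $\PP(W)$ of lines $\ell\subset W$, write $[a;b,c]=\ell^{-a}\otimes\Sigma^{(b,c)}(W/\ell)^\vee$. For $a\ge b\ge c$ its cohomology is $\Sigma^{(a,b,c)}W^\vee$, in degree zero. Let
\[
 Z=\{(\ell,\phi)\mid\phi(\ell)=0\}\subset\PP(W)\times\Hom(W,V),\qquad
 Q_\beta\coloneqq R\Gamma\bigl(Z,[\beta_3+8;\beta_1+1,\beta_2+1]\bigr).
\]
The direct image of $\cO_Z$ on $\PP(W)$ is $\Sym(W/\ell\otimes V^\vee)$. Tensoring with it can only lower the last two entries. Hence $Q_\beta$ is a module and (2) holds. It is an $\bar R$-module because $\sigma$ vanishes on maps of rank at most two.

The relative dualizing complex of $Z\to\Hom(W,V)$ is the line bundle $[8;1,1]$, placed in degree $8$. Therefore $\RHom(Q_\beta,R)$, as a complex of modules, is $R\Gamma(Z,[-\beta_3;-\beta_2,-\beta_1])[-8]$. The same reasoning now gives (3).

The minimal resolution of $Q_\beta$ is obtained by pushing forward the Koszul complex $\bigwedge^\bullet(\ell\otimes V^\vee)$ of $Z$ \cite[Theorem~5.1.2]{Wey03}. By Bott's theorem its weights are
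\[
 \begin{array}{ll}
 (c,\beta_1+1,\beta_2+1),&\beta_1+1\le c\le\beta_3+8,\\
 (\beta_1,c,\beta_2+1),&\beta_2+1\le c\le\beta_1,\\
 (\beta_1,\beta_2,c),&\beta_3\le c\le\beta_2.
 \end{array}
\]
A weight in the last row has degree $c-\beta_3-8$ and multiplicity $\binom{10}{c-\beta_3}$, and the other weights have degree greater than $-8$. Since $\beta_2-\beta_3\ge3$ and $\beta_1-\beta_2\le1$, the first two rows are good. Inspecting the last row gives (1).
\end{proof}

\begin{lem}\label{lem:correction}
There is a triangle $C_U\to K_U\to\widetilde K_U$ in $\Db(\bar R)$ such that all weights of $\widetilde K_U$ are good, and $C_U$ is an iterated extension of objects $Q_\beta[-d]$ with $d\ge|\beta|+8-\beta_3$.
\end{lem}

\begin{proof}
Put $A_0=K_U$ and $Q_i=Q_{\beta^i}$, and let $A_i$ be the cone of the evaluation map
\[
 \RHom_{\bar R}(Q_i,A_{i-1})\otimes Q_i\to A_{i-1}.
\]
Assume inductively that each weight of $A_{i-1}$ is good or equals $\beta^j$ with $j\ge i$. For such a weight $\nu$ and $k\le0$, Lemma~\ref{lem:staircase}(3) shows that $\RHom_R(Q_i(k),P_\nu)=0$ unless $k=0$ and $\nu=\beta^i$. With \eqref{eq:les}, this yields
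\[
 \RHom_{\bar R}(Q_i,A_{i-1})=\RHom_R(Q_i,A_{i-1})=m_{\beta^i}(A_{i-1})[-8].
\]
The generator of $\Ext^8_R(Q_i,P_{\beta^i})$ is the projection to the last term of the resolution. So the evaluation map is an isomorphism on $m_{\beta^i}$. By Lemma~\ref{lem:staircase}(1), the induction continues. Set $\widetilde K_U=A_4$.

For $i\le3$, the space $m_{\beta^i}(A_{i-1})=m_{\beta^i}(K_U)$ lies in degree $|\beta^i|$, which gives $d=|\beta^i|+8$. The space $m_{\beta^4}(A_3)$ receives a contribution in degree $9$ from $K_U$ and one in degree $8$ from $Q_1[-15]$. This gives $d\ge16=|\beta^4|+7$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
We have $rQ_\beta=0$, so $r\widetilde K_U=rK_U$. Also $\sExt^*(Q_\beta,\widetilde K_{U'})=0$ by \eqref{eq:bound} and Lemma~\ref{lem:staircase}(3). Lemma~\ref{lem:bridge} therefore gives
\[
 \Ext^n(E_U,E_{U'})=\sExt^n(\widetilde K_U,\widetilde K_{U'})=\sExt^n(K_U,\widetilde K_{U'}).
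\]

We first estimate $\sExt^n(K_U,Q_\beta[-d])$ by \eqref{eq:bound}. A contribution requires a weight $\mu$ of $K_U$ and an integer $k$ with $n=d-|\mu|-2k$ and $\Hom(P_\nu,Q_\beta)\neq0$, where $\nu=\mu+(k,k,k)$. By Lemma~\ref{lem:staircase}(2), $k=\beta_3+8-\mu_1\ge\beta_3+4$, and
\[
 n=d-|\nu|+k\ge(|\beta|+8-\beta_3)-(|\beta|+10)+(\beta_3+4)=2.
\]
Thus $\sExt^n(K_U,C_{U'})=0$ for $n\le1$, and $\Ext^n(E_U,E_{U'})=\sExt^n(K_U,K_{U'})$ for $n\le0$.

The group $\Ext^i_R(K_U(k),K_{U'})$ is a subquotient of the invariants in
\[
 \textstyle\bigoplus_j\bigwedge^i(W^\vee\otimes V/U)\otimes(\det W)^k\otimes\Sym^j(W\otimes U'^\vee).
\]
Invariance under the center forces $i=3k+j$, so the contribution in \eqref{eq:bound} is to degree $n=i-2k=(i+2j)/3$. Hence nothing occurs for $n<0$. For $n=0$ only $\Hom_R(\cO_{\Hom(W,U)},\cO_{\Hom(W,U')})$ occurs, and it is $\C$ if $U=U'$ and zero otherwise. Finally, $E_U\ne0$ because $v^2=2$.
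\end{proof}

\section{Mukai families and the relative Ext complex}\label{sec:family}

\begin{dfn}
Let $\cA\subset\Db(Y)$ be a K3 category and $M$ a projective fourfold of $\mathrm{K3}^{[2]}$-type. A \emph{Mukai family} is a perfect complex $\cE$ on $Y\times M$ with fibers $E_x\in\cA$, of a class $v$ with $v^2=2$, such that:
\begin{itemize}
\item[(M1)] each $E_x$ is simple, and $\Ext^{\le0}(E_x,E_y)=0$ for $x\ne y$;
\item[(M2)] $\Theta\colon v^\perp\to H^2(M,\Z)$ is a Hodge isometry.
\end{itemize}
Here $\Phi$ and $\Theta$ are defined as in the Introduction.
\end{dfn}

By Theorem~\ref{thm:akazawa} and Proposition~\ref{prop:ext}, the Debarre--Voisin family is a Mukai family. From now on, $(\cA,M,\cE)$ denotes an arbitrary Mukai family unless stated otherwise.

Let $\cR$ be the relative morphism complex on $M\times M$, with fiber $\RHom(E_x,E_y)$ at $(x,y)$. By (M1) and Serre duality, this fiber has Poincar\'e polynomial
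\begin{equation}\label{eq:r}
 r_{xy}=2t\quad(x\ne y),\qquad r_{xx}=1+4t+t^2.
\end{equation}
Off the diagonal $\Delta$ we thus have $\cR=\cW[-1]$, with $\cW$ a vector bundle of rank two. The classifying map $M\to\mathfrak M(v)$ is an injective map between smooth spaces of dimension four, so it is an open immersion. In particular, the Kodaira--Spencer map $T_xM\to\Ext^1(E_x,E_x)$ is bijective.

Put $\theta=\Theta(v)$, and let $L$ be the line bundle with $c_1(L)=\theta$. Tensoring $\cE$ by a line bundle $L_0$ on $M$ changes $\theta$ to $\theta+2c_1(L_0)$.

\begin{lem}\label{lem:chern}
We have $c_1(\cR)=\theta\otimes1-1\otimes\theta$. The component of $\ch_2(\cR)$ in $H^2(M,\Q)^{\otimes2}$ is $q^{-1}+\frac12\theta\otimes\theta$, where $q^{-1}$ is the tensor dual to $q$. The class $\theta/2$ generates the discriminant group of $H^2(M,\Z)$, which has order two.
\end{lem}

\begin{proof}
Choose an orthogonal basis $e_0=v,e_1,\dots,e_{23}$ of $\wH(\cA,\Q)$, and write $[\cE]=\sum e_i\boxtimes y_i$ in rational topological $K$-theory. Then $y_0$ has rank one, the other $y_i$ have rank zero, and $\Theta(e_i)=e_i^2\,c_1(y_i)$. Since $[\cR]=-\sum e_i^2\,y_i^\vee\boxtimes y_i$, the first two assertions follow from (M2).

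Choose an integral class $s$ with $(v,s)=1$. Then $2s-v\in v^\perp$ is not divisible by two and pairs evenly with $v^\perp$. Its image $2\Theta(s)-\theta$ is congruent to $\theta$ modulo two.
\end{proof}

The next lemma is due to Markman \cite[Proposition~4.1]{Mar20} for sheaves on K3 surfaces; see also \cite[Proposition~3.1]{GZ26}. Let $\omega$ be the symplectic form of $M$, and let $\mathcal N=\cO(-1)^{\perp_\omega}/\cO(-1)$ be the relative null-correlation bundle on $\PP(T_M)$.

\begin{lem}\label{lem:local}
Near a point of $\Delta$, the complex $\cR$ has the form
\[
 \cO\xrightarrow{\ a\ }F\xrightarrow{\ \Omega(a,-)\ }\cO
\]
in degrees $0,1,2$. Here $F=\cO^4$, the form $\Omega$ is symplectic, and the entries of $a$ generate the ideal of $\Delta$. On the blowup of $\Delta$, let $\wW$ be the first cohomology sheaf of the pullback of $\cR$, modulo torsion. Then $\wW$ is a vector bundle extending $\cW$, and its restriction to the exceptional divisor $\PP(T_M)$ is $\mathcal N$.
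\end{lem}

\begin{proof}
By \eqref{eq:r}, a minimal local model is $\cO\xrightarrow{a}\cO^4\xrightarrow{b}\cO$, and $a,b$ vanish on $\Delta$. The normal derivative of $a$ is the Kodaira--Spencer map, so its entries generate the ideal of $\Delta$. By Serre duality, so do those of $b$. The entries of $a$ form a regular sequence and $ba=0$. Hence $b=\Omega(a,-)$ for an alternating form $\Omega$, which must be nondegenerate.

Along $\Delta$, the three terms are the cohomology sheaves $\cO_M,T_M,\cO_M$ of $\cR|_\Delta$, and the normal derivatives of $a,b$ are independent of the model. So $\Omega|_\Delta$ is a global two-form, a nonzero multiple of $\omega$. On the blowup, $a$ spans a line subbundle $\ell\subset F$ after saturation, and $\wW=\ell^\perp/\ell$.
\end{proof}

We will use the following observation twice. Let $K$ be locally a complex of vector bundles in degrees $0,1,2$ on a smooth variety, and let $j$ be the inclusion of the complement of a closed subset of codimension four. The local cohomology of $K$ along this subset starts in degree at least four. Therefore
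\begin{equation}\label{eq:hartogs}
 K\simeq\tau_{\le2}Rj_*j^*K.
\end{equation}

\section{The symmetric square}\label{sec:square}

The construction in this section is that of Li Bassi \cite[Lemmas~3.2 and 3.3]{LB26}. We give a short proof adapted to Mukai families.

Put $\cS=\Sym^2\cA$. Let $\cG$ be the external square of $\cE$ over $M$, tensored by $L^{-1}$. It defines a functor $\Psi\colon\Db(M)\to\cS$ with $\Psi(\cO_x)=G_x\coloneqq E_x\boxtimes E_x$. The space $\Ext^*(G_x,G_y)$ is the graded symmetric square of $\Ext^*(E_x,E_y)$. The Serre functor of $\cS$ is $[4]$ up to a character of $\mathfrak S_2$, and the character is trivial because $\Ext^4(G_x,G_x)\neq0$.

\begin{lem}\label{lem:monad}
The kernel of $\Psi^R\Psi$ is $\cO_\Delta\oplus\cO_{M\times M}[2]$, and the unit is the inclusion of the first summand.
\end{lem}

\begin{proof}
The kernel is $\Sym^2\cR\otimes(L\boxtimes L^{-1})[4]$. In the model of Lemma~\ref{lem:local}, let $e,f$ be the generators in degrees $0,2$. For $u,w\in F$, the differential of $\Sym^2\cR$ is
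\begin{gather*}
 d(e^2)=2ea,\qquad d(eu)=a\wedge u+\Omega(a,u)ef,\qquad d(ef)=af,\\
 d(u\wedge w)=\bigl(\Omega(a,u)w-\Omega(a,w)u\bigr)f,\qquad d(uf)=\Omega(a,u)f^2.
\end{gather*}
Let $\varpi\in\bigwedge^2F$ be the bivector dual to $\Omega$, normalized by $\Omega(\varpi)=2$. Then $\varpi+ef$ is closed. It spans a complement to the graph $\{\xi+\Omega(\xi)ef\mid\xi\in\bigwedge^2F\}$ in degree two, and this graph contains the boundaries. Identify $\bigwedge^3F$ with $F$ by contraction with $\Omega$. The subcomplex with the graph as its middle term then becomes the Koszul complex of $a$, up to nonzero scalars.

Hence $\Sym^2\cR$ has two cohomology sheaves: a line bundle in degree two and $\cO_\Delta$ in degree four. The line bundle is $\det\cW$ off $\Delta$, so it is $L^{-1}\boxtimes L$. Since $\Ext^i(\cO_\Delta,\cO_{M\times M})=0$ for $i<4$, the complex splits and the unit is as stated.
\end{proof}

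\begin{prop}\label{prop:square}
There is an equivalence $\Xi\colon\Db(M)\to\cS$ such that $\Xi^{-1}\Psi$ has kernel the ideal sheaf $I_\Delta$. With $P=\Xi(\cO_M)$, every $N\in\cS$ satisfies
\begin{equation}\label{eq:comonad}
 \Psi\Psi^R(N)\simeq N\oplus\RHom(P,N)\otimes P[2].
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: The object $P$.} Put $B=\Psi(\cO_M)$, $\mathsf A=\Ext^*(B,B)$ and $\mathsf H=H^*(\cO_M)=\C[\eta]/\eta^3$. By Lemma~\ref{lem:monad}, $\mathsf A=\mathsf H\oplus\mathsf Hu\mathsf H$, where $u$ has degree $-2$ and generates a free bimodule. For degree reasons,
\[
 u^2=0,\qquad u\eta u=cu,\qquad u\eta^2u=d+d'u\eta+d''\eta u
\]
with scalars $c,d,d',d''$. The Serre trace vanishes on $\mathsf Hu\mathsf H$, since it is cyclic and $\eta^3=0$. By Serre duality, $\mathsf Hu\mathsf H$ is therefore not an ideal, so $d\ne0$.

Multiplying the last relation by $u$ on either side gives $d+cd''=d+cd'=0$. Thus $c\ne0$, and we rescale $u$ so that $c=1$. Multiplying it on the left by $u\eta$ then gives $d''=1$. With $\eta'=\eta-u\eta^2$, the relation becomes $u\eta'+\eta'u=1$. Together with $u^2=0$, this shows that $u\eta'$ and $\eta'u$ are complementary idempotents whose images differ by a shift by two. So
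\begin{equation}\label{eq:B}
 B\simeq P[-2]\oplus P[-4]
\end{equation}
for some $P\in\cS$. Counting dimensions and using Serre duality gives $\Ext^*(P,P)=\C[\zeta]/\zeta^3$ with $\deg\zeta=2$. By Krull--Schmidt, $\Psi^RP=\cO_M[4]\oplus\cO_M[2]$. Hence $\Ext^*(G_x,P)=\C\oplus\C[-2]$, and there is a map $g\colon\cG\to P\boxtimes\cO_M$ with all $g_x\ne0$.

We claim that $\zeta g_x\ne0$. Otherwise $\zeta$ annihilates $\Ext^*(G_x,P)$. By \eqref{eq:B}, every element of $\mathsf A^4$ then annihilates $\Ext^*(G_x,B)$. But Lemma~\ref{lem:monad} shows that $\Ext^*(G_x,B)$ contains a free $\mathsf H$-module, on which $\eta^2$ acts nontrivially.

\emph{Step 2: Full faithfulness.} Let $\Xi$ have kernel $\operatorname{Cone}(g)$, and put $K_x=\Xi(\cO_x)$. By Step~1, the map $\Ext^*(P,P)\to\Ext^*(G_x,P)$ is surjective. Dually, $\Ext^*(P,G_x)\to\Ext^*(P,P)$ is injective, with image spanned by $\zeta$ and $\zeta^2$. Thus $\RHom(P,K_x)=\C$, and $\zeta$ factors through every $g_y$.

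Let $x\ne y$. Then $\Ext^*(G_x,G_y)=\C[-2]$ maps onto $\C\zeta g_x\subset\Ext^*(G_x,P)$. So $\RHom(G_x,K_y)=\C$, generated by $G_x\to P\to K_y$. Therefore $\RHom(P,K_y)\to\RHom(G_x,K_y)$ is an isomorphism, and $\RHom(K_x,K_y)=0$.

For $x=y$ we have $\Ext^{<0}(G_x,K_x)=0$, because $\Hom(G_x,G_x)=\C$ injects into $\Hom(G_x,P)$. It follows that $K_x$ is simple. Serre duality gives $\Ext^{>4}(K_x,K_x)=0$. By the Bondal--Orlov criterion, $\Xi$ is fully faithful.

\emph{Step 3: Essential surjectivity.} We have an orthogonal decomposition $\cS=\cS_1\oplus\cS_2$, where $\cS_1$ is the image of $\Xi$. The indecomposable object $G_x$ lies in $\cS_1$, since it maps nontrivially to $K_y$. As $\Ext^*(G_x,G_x\otimes\mathrm{sgn})\ne0$ and $\cS_1$ is indecomposable, $\cS_1$ is stable under tensoring with the sign character. So $\cS_1$ and $\cS_2$ remain orthogonal in $\cA\boxtimes\cA$, which they generate up to summands. That category is indecomposable, so $\cS_2=0$.

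\emph{Step 4: The two formulas.} Since $\RHom(P,K_x)=\C$ for all $x$, the object $\Xi^{-1}P$ is a line bundle. The induced map $\Xi^{-1}P\boxtimes\cO_M\to\cO_\Delta$ is nonzero on each fiber, hence surjective. Thus $\Xi^{-1}P\simeq\cO_M$, and $\Xi^{-1}\Psi$ has kernel $I_\Delta$. Both $I_\Delta$ and the kernel $I_\Delta^\vee[4]$ of the right adjoint are invariant under transposition. So $\Xi^{-1}\Psi\Psi^R\Xi$ has as kernel the transpose of the kernel of $\Psi^R\Psi$. This is $\cO_\Delta\oplus\cO_{M\times M}[2]$, which proves \eqref{eq:comonad}.
\end{proof}

\section{The Mukai functor and reconstruction}\label{sec:functor}

\subsection{The composition with the adjoint}

By Serre duality, $\Phi^R$ has kernel $\cE[2]$. Hence $\Phi\Phi^R$ has kernel $\cR[2]$.

\begin{lem}\label{lem:poincare}
The Poincar\'e polynomial of $\Ext^*_M(\Phi E_x,\Phi E_y)$ is $(1+t^2)r_{xy}$.
\end{lem}

\begin{proof}
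Off $x$, the complex $\Phi E_x[1]$ is a rank-two bundle with determinant $L^{-1}$. So \eqref{eq:hartogs} gives
\[
 \cR|_{x\times M}\simeq(\Phi E_x)^\vee[-2]\simeq\Phi E_x\otimes L.
\]
Let $N_{xy}\in\cS$ be the object induced from $E_x\boxtimes E_y$. By the displayed formula, the relative morphism complexes from $\cG$ to $N_{xy}$ and from $N_{xy}$ to $\cG$ are both $\Phi E_x\otimes\Phi E_y\otimes L$. Consequently,
\begin{align}
 \RHom(N_{xy},\Psi\cO_M)&\simeq\RHom_M(\Phi E_x,\Phi E_y)[-2],\label{eq:two}\\
 \RHom(N_{zw},\Psi\Psi^RN_{xy})&\simeq R\Gamma(M,\Phi E_x\otimes\Phi E_y\otimes\Phi E_z\otimes\Phi E_w\otimes L^2)[4].\label{eq:four}
\end{align}
Let $p_{xy}=p_{yx}$ be the Poincar\'e polynomial of $\Ext^*(N_{xy},P)$. By \eqref{eq:B} and \eqref{eq:two}, the polynomial we seek is $(1+t^2)p_{xy}$. Serre duality on $M$ gives $t^2p_{xy}(t^{-1})=p_{xy}(t)$. So $p_{xy}$ is also the Poincar\'e polynomial of $\RHom(P,N_{xy})[2]$.

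By \eqref{eq:comonad}, the left side of \eqref{eq:four} has Poincar\'e polynomial
\[
 r_{xz}r_{yw}+r_{xw}r_{yz}+p_{xy}p_{zw}.
\]
The right side of \eqref{eq:four} is symmetric in the four points. Exchanging $y$ and $z$ yields
\[
 p_{xy}p_{wz}-p_{xz}p_{wy}=r_{xy}r_{wz}-r_{xz}r_{wy}.
\]
Let the indices run over three distinct points. The resulting $3\times3$ matrices $p$ and $r$ over $\Q(t)$ have the same adjugate, and $r$ is invertible because $r(0)=1$. Hence $p=\pm r$. All coefficients are nonnegative, so $p=r$.
\end{proof}

The generator $\eta\in H^2(\cO_M)$ acts on the identity functor of $\Db(M)$, and thus on $\Phi^R\Phi$. Let $\iota\colon\id\to\Phi^R\Phi$ be the unit.

\begin{prop}\label{prop:P1}
The map $(\iota,\eta\iota)\colon\id\oplus\id[-2]\to\Phi^R\Phi$ is an isomorphism.
\end{prop}

\begin{proof}
Let $f_x$ generate $\Ext^2(E_x,E_x)$. We first show that $\eta\,\Phi(f_x)\ne0$. For $\xi\in T_xM=\Ext^1(E_x,E_x)$, the class $\Phi(\xi)$ is the Kodaira--Spencer class of the family $y\mapsto\cR|_{M\times y}$, that is, the contraction of the Atiyah class of $\cR$ with $\xi$. Up to a nonzero constant, $\tr\Phi(\xi_1\xi_2)\in H^2(\cO_M)$ is therefore the value at $(\xi_1,\xi_2)$ of the component of $\ch_2(\cR)$ in $H^2(\cO_M)\otimes H^0(\Omega^2_M)$. By Lemma~\ref{lem:chern}, this component is a nonzero multiple of $\eta\otimes\omega$. So $\tr\Phi(f_x)$ is a nonzero multiple of $\eta$, and $\tr(\eta\,\Phi(f_x))\ne0$.

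Next, the map
\[
 \Ext^i(E_x,E_y)\oplus\Ext^{i-2}(E_x,E_y)\to\Ext^i(\Phi E_x,\Phi E_y),\qquad(f,g)\mapsto\Phi(f)+\eta\,\Phi(g),
\]
is injective. Indeed, let $(f,g)$ be in the kernel. If $g\ne0$, choose $g'$ with $g'g=f_x$. Then $g'f\in\Ext^4(E_x,E_x)=0$, so $\eta\,\Phi(f_x)=0$, which is false. If $g=0$ and $f\ne0$, we get $\Phi(f_x)=0$ in the same way. By Lemma~\ref{lem:poincare}, the map is bijective.

Thus the cone $Z$ of $(\iota,\eta\iota)$ satisfies $\Phi(ZE_y)=0$ for all $y$. If $\Phi A=0$, then $\Psi^R(A\boxtimes A)=0$, and $A=0$ by \eqref{eq:comonad}. So $ZE_y=0$ for all $y$. By adjunction $\Phi Z^R=0$, hence $Z^R=0$ and $Z=0$.
\end{proof}

\subsection{Recovering the category}

The following is a version of the reconstruction in \cite{MM15,GZ26}.

\begin{prop}\label{prop:reconstruct}
Let $(\cA,M,\cE)$ and $(\cA',M,\cE')$ be Mukai families with $\cW\simeq\cW'$. Then there is an equivalence $\cA\simeq\cA'$ taking $\cE$ to $\cE'$.
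\end{prop}

\begin{proof}
By \eqref{eq:hartogs} we have $\cR\simeq\cR'$, so $\Phi\Phi^R\simeq\Phi'\Phi'^R$. Put $H=\Phi'^R\Phi$. Then
\[
 \Phi'H\simeq\Phi\Phi^R\Phi\simeq\Phi\oplus\Phi[-2].
\]
By Proposition~\ref{prop:P1}, composition with $\Phi'$ is faithful, $\Hom(\Phi,\Phi)=\C$, and $\Ext^{<0}(\Phi,\Phi)=0$. By adjunction, $\Ext^{-2}(H,H)=\Ext^{-2}(\Phi'H,\Phi)$ is spanned by one element $u\ne0$. The only possible component of $\Phi'u$ maps the second summand to the first, and we normalize it to be the identity.

The class $\eta$ also acts on $H$. By the construction of the splitting, $\Phi'\eta$ maps the first summand identically to the second. Hence $\Phi'(u\eta)$ is a projector onto the first summand. By faithfulness, $u\eta$ is idempotent. Its image $F$ satisfies $\Phi'F\simeq\Phi$. It follows that
\[
 \id\oplus\id[-2]\simeq F^R\Phi'^R\Phi'F\simeq F^RF\oplus F^RF[-2].
\]
By Krull--Schmidt, $F^RF\simeq\id$. The unit of $F$ is then a nonzero scalar, so $F$ is fully faithful, hence an equivalence. Passing to right adjoints in $\Phi'F\simeq\Phi$ gives $F\Phi^R\simeq\Phi'^R$. This says that $F$ takes $\cE$ to $\cE'$.
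\end{proof}

\section{Conic divisors and twisted K3 surfaces}\label{sec:conic}

A \emph{conic divisor} in $M$ is a smooth divisor $D$ with a smooth $\PP^1$-fibration $\pi\colon D\to S$ over a K3 surface, whose fibers $C$ satisfy $C\cdot z=q(D,z)$ for all $z\in H^2(M,\Z)$. By adjunction, $q(D)=D\cdot C=-2$. The form $\omega|_D$ is pulled back from $S$. Hence $T_C^\perp=T_D|_C$, and $T_C^\perp/T_C$ is trivial.

\subsection{Restriction to the fibers}

Fix a Mukai family and a conic divisor. By Lemma~\ref{lem:chern}, $\theta\cdot C=2k$ is even. Put $\cE_C=\cE|_{Y\times C}\otimes\cO_C(-k)$. For two fibers, the relative morphism complex from $\cE_C$ to $\cE_{C'}$ is $\cR_{C,C'}=\cR|_{C\times C'}\otimes\cO(k,-k)$. Lemma~\ref{lem:chern} gives
\begin{equation}\label{eq:chC}
 \ch(\cR_{C,C'}[1])=2+2[\mathrm{pt}].
\end{equation}

\begin{lem}\label{lem:CC}
Let $\Delta_C\simeq\PP^1$ be the diagonal of $C\times C$. The complex $\cR_{C,C}[1]$ is an iterated extension of $\cO_{\Delta_C}(2)$, $\cV$ and $\cO_{\Delta_C}[-1]$. Here $\cV$ is the restriction of $\wW$ to the strict transform of $C\times C$, twisted by $\cO(k,-k)$. The bundle $\cV$ is trivial.
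\end{lem}

\begin{proof}
In the model of Lemma~\ref{lem:local}, the section $a|_{C\times C}$ vanishes to order one along $\Delta_C$. So the torsion of $\mathcal H^1(\cR_{C,C})$ is the normal bundle of $\Delta_C$, the quotient by the torsion is $\cV$, and $\mathcal H^2(\cR_{C,C})=\cO_{\Delta_C}$. By \eqref{eq:chC}, $\ch(\cV)=2$.

The bundle $\cV|_{\Delta_C}=T_C^\perp/T_C$ is trivial. Taking the leading term of a section along $\Delta_C$ shows that $H^0(\cV(-n\Delta_C))=0$ for $n\ge1$. In particular, $H^2(\cV)=H^0(\cV(-2\Delta_C))^\vee=0$, so $h^0(\cV)\ge\chi(\cV)=2$. Moreover, $H^0(\cV)$ injects into $H^0(\cV|_{\Delta_C})$. We obtain a map $\cO^2\to\cV$ which is invertible along $\Delta_C$. Its determinant is a nonzero constant.
\end{proof}

\begin{lem}\label{lem:splitting}
For $y\notin C$, we have $\cW|_{C\times y}(k)\simeq\cO(j)\oplus\cO(-j)$ with $j\in\{0,1\}$.
\end{lem}

\begin{proof}
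The bundle has degree zero, so it has this form for some $j=j(y)\ge0$. We first show that $j=0$ for general $y$. Take $x\in C$ and a small disc $\gamma$ through $x$ with $\omega(T_xC,T_x\gamma)\ne0$. The strict transform of $C\times\gamma$ is its blowup at $(x,x)$. Its fiber over $x\in\gamma$ is the union of $C$ and the nonisotropic line $\PP(T_xC+T_x\gamma)$. Twist $\wW$ by the pullback of $\cO_C(k-1)$. The result is $\cO(-1)^2$ on $C$, by Lemma~\ref{lem:CC}. It is trivial on the line, because $\mathcal N$ is trivial on nonisotropic lines. So it has no sections on this fiber, nor on nearby fibers.

Now let $\mathcal T$ be the direct image on $M$ of $\cR|_{C\times M}\otimes\cO_C(k-1)$. Riemann--Roch and Lemma~\ref{lem:chern} give
\[
 c_1(\mathcal T)=[D]+k\theta-k\theta=[D].
\]
On $M\setminus C$, the complex $\mathcal T$ is locally a square matrix in degrees $1,2$, of corank $j(y)$ at $y$. Its determinant is nonzero, and defines an effective divisor of class $[D]$. This divisor is $D$, because $D$ is covered by curves on which it is negative. The corank is at most the multiplicity of the determinant, and $D$ is smooth. Hence $j\le1$.
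\end{proof}

\subsection{The K3 surface and the family}

\begin{prop}\label{prop:K3}
There exist a class $\alpha\in\operatorname{Br}(S)$, an equivalence $\cA\simeq\Db(S,\alpha)$, an $\alpha$-twisted bundle $B$ of rank two, and an $S$-isomorphism of $D$ with the bundle $\PP(B)$ of rank-one quotients, with the following property. For $x\in D$, the object $E_x$ is the kernel of the corresponding quotient $B\to\cO_{\pi(x)}$.
\end{prop}

\begin{proof}
Integrating along $C$, define objects of $\cA$ by
\[
 A_C=R\Gamma(C,\cE_C)[1],\qquad B_C=R\Gamma(C,\cE_C(-1))[1].
\]
Each $x\in C$ gives a section of $\cO_C(1)$, and so a triangle
\begin{equation}\label{eq:EBA}
 E_x\to B_C\to A_C.
\end{equation}
Duality on $C$ gives
\[
 \RHom\bigl(R\Gamma(\cE_C(i)),R\Gamma(\cE_{C'}(i'))\bigr)=R\Gamma\bigl(C\times C',\cR_{C,C'}(-i-2,i')[1]\bigr).
\]
Apply this with $C'=C$ and use Lemma~\ref{lem:CC}. We find
\[
 \RHom(B_C,A_C)=\C^2,\qquad\RHom(B_C,B_C)=\C\oplus\C[-2],
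\]
and $\RHom(A_C,A_C)$ is an iterated extension of $\C$, $\C^2[-1]$ and $\C[-2]$. So $A_C$ is nonzero and simple, and $\chi(A_C,A_C)=0$.

For $C'\ne C$ we have $\Ext^i(A_C,A_{C'})=H^i(C\times C',\cW(k-2,-k))$. By Lemma~\ref{lem:splitting}, this vanishes for $i\le0$. It vanishes for $i\ge2$ by Serre duality in $\cA$, and then for $i=1$ because $\chi=0$.

The bundle $\cO_\pi(1)$ exists locally on $S$, so the $A_C$ form a twisted family over $S$. By the Bondal--Orlov criterion, it defines an equivalence $\Db(S,\alpha)\simeq\cA$ which takes points to the $A_C$.

For $x\notin C'$, Lemma~\ref{lem:splitting} gives
\[
 \RHom(A_{C'},E_x)=R\Gamma(C',\cW|_{C'\times x}(k-2))[-1]=\C^2[-2].
\]
By \eqref{eq:EBA}, $\RHom(A_{C'},B_C)=\C^2[-2]$ for $C'\ne C$. The same holds for $C'=C$ by Serre duality. So $B_C$ is a twisted vector bundle of rank two on $S$. It is rigid and moves in a connected family, so it is a bundle $B$ independent of $C$.

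The linear map $H^0(\cO_C(1))\to\Hom(B_C,A_C)$ is injective, since each $E_x$ in \eqref{eq:EBA} is indecomposable. Hence it is bijective. These maps vary algebraically with $C$, and their projectivizations give $D\simeq\PP(B)$.
\end{proof}

\begin{prop}\label{prop:conic-unique}
Suppose that $M$ contains a conic divisor. If $\cE,\cE'$ are Mukai families over $M$ with $\theta=\theta'$, then $\wW\simeq\wW'$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:K3} to both families. The isomorphism $\PP(B)\simeq D\simeq\PP(B')$ comes from an isomorphism of $B'$ with the tensor product of $B$ and a twisted line bundle. Tensoring by this line bundle identifies $\cA$ with $\cA'$ in such a way that $E_x\simeq E'_x$ for all $x\in D$.

The two open immersions $M\to\mathfrak M(v)$ now agree on $D$. Their overlap defines a birational self-map $g$ of $M$, which is an isomorphism near $D$ and the identity on $D$. The restriction $H^2(M,\Q)\to H^2(D,\Q)$ is injective, by the Fujiki relation
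\[
 \int_Dxyz=q(D,x)q(y,z)+q(D,y)q(x,z)+q(D,z)q(x,y).
\]
Thus $g$ acts trivially on $H^2(M,\Z)$. It preserves an ample class, so it is biregular, and it is the identity by (H1).

Therefore $\cE$ and $\cE'$ differ by a line bundle over an open set $M^\circ\supset D$. The complement of $M^\circ$ contains no divisor, again by injectivity of the restriction. The line bundle is trivial, because $\theta=\theta'$ and $\operatorname{Pic}(M)$ is torsion-free. So $\wW$ and $\wW'$ agree outside codimension two, hence everywhere.
\end{proof}

\subsection{Existence of conic divisors}

The next lemma is a special case of the wall-crossing analysis of Bayer--Macr\`i \cite{BM14b}.

\begin{lem}\label{lem:facet}
Suppose that $M$ carries a Mukai family. Let $\delta\in\NS(M)$ have square $-2$ and divisibility one, and assume that $\delta^\perp$ contains a facet of the nef cone. Then $M$ contains a conic divisor.
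\end{lem}

\begin{proof}
Identify $H^2(M,\Z)$ with $v^\perp$. Since $v-\delta$ is isotropic, $\wH(\cA,\Z)$ is the Mukai lattice of a twisted K3 surface, on which we now work. Choose a very general point $x$ of the facet. The integral Hodge classes orthogonal to $x$ form the lattice $\Z v\oplus\Z\delta$, which is primitive because $\delta$ has divisibility one. By (S1), there is a stability condition $\tau_0$ with charge plane $\langle x,v-\epsilon\delta\rangle$, where $0<\epsilon\ll1$. By (S2) and (H1), $M\simeq M_\tau(v)$ for a suitable $\tau$ near $\tau_0$.

A $\tau_0$-stable object with the phase of $v$ has class $mv+n\delta$, where $m^2-n^2\ge-1$ and $m+\epsilon n>0$. Its class is thus $\delta$, or it satisfies $m\ge1$ and $|n|\le m$. The only nontrivial decomposition of $v$ into such classes is $(v-\delta)+\delta$, and neither summand decomposes further. So there is a single $\tau_0$-stable object $B$ of class $\delta$, and the $\tau_0$-stable objects $A$ of class $v-\delta$ form a K3 surface $S$. We have $\RHom(A,B)=\C^2[-1]$.

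The $\tau$-stable objects $E$ of class $v$ which are not $\tau_0$-stable are exactly the nonsplit extensions of some $A$ and $B$, in the order prescribed by $\tau$. They are parametrized by a smooth $\PP^1$-fibration $D\to S$. The extension is recovered from $E$, also in families, through $\Hom(B,E)$ or $\Hom(E,B)$. So $D\to M$ is a proper monomorphism, that is, a closed immersion.

Off $D$ we have $\RHom(E,B)=0$. Hence $\delta$ is a multiple of $[D]$, and $\delta=\pm[D]$. Over a fiber $C$, the family is an extension of $A\boxtimes\cO_C$ and $B\boxtimes\cO_C(\pm1)$. This gives $C\cdot z=\pm q(D,z)$, and the sign is positive because $D\cdot C=-2$.
\end{proof}

For $\Pi\subset\NS(M)$, let $\Def(M,\Pi)$ be the locus in the Kuranishi space where $\Pi$ remains algebraic.

\begin{lem}\label{lem:density}
Let $\Pi\subset\NS(M)$ be primitive of rank at most $8$, containing $\theta$ and an ample class $\kappa$. There are points $t\in\Def(M,\Pi)$, arbitrarily close to the origin, such that $M_t$ has a class $\delta$ as in Lemma~\ref{lem:facet}.
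\end{lem}

\begin{proof}
\emph{Step 1: A supply of $(-2)$-classes.} Put $\Lambda=H^2(M,\Z)$. Call $\delta\in\Lambda$ \emph{suitable} if $q(\delta)=-2$ and its image in $\Lambda/\Pi$ is primitive. The lattice $\Pi^\perp$ is indefinite of rank at least $15$, and its discriminant group has at most $9$ generators. So it contains a hyperbolic plane \cite[Corollary~1.13.5]{Nik80}, and hence a suitable class $\delta_0$.

Take a general integral isotropic vector $e$, so that $m=q(\delta_0,e)\ne0$. Take a general integral vector $b\perp e,\delta_0$, so that $q(b)\ne0$ and $\delta_0\notin\Pi_\Q+\Q b+\Q e$. The vectors
\[
 \delta_n=\delta_0+nm\,b-\tfrac12n^2m\,q(b)\,e
\]
have square $-2$, and the lines they span tend to $\R e$. Choose an integral linear form which vanishes on $\Pi,b,e$ and has a value $n_0\ne0$ on $\delta_0$. A prime dividing $\delta_n$ in $\Lambda/\Pi$ divides $n_0$. If $n_0\mid n$, it therefore divides $\delta_0$ in $\Lambda/\Pi$, which is impossible. So these $\delta_n$ are suitable. Rational isotropic lines are dense among real ones. Hence every real isotropic ray is a limit of rays of suitable classes.

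Apply this to $\kappa+\lambda$, where $\lambda\in H^{1,1}(M,\R)\cap\Pi_\R^\perp$ has $q(\lambda)=-q(\kappa)$. The pairing of the period with $\kappa+\lambda$ vanishes at the origin of $\Def(M,\Pi)$, but not identically. By Hurwitz's theorem, we find $t$ arbitrarily close to the origin and a suitable $\delta$ which is algebraic on $M_t$. Taking $t$ very general with this property, we have $\NS(M_t)=\Pi\oplus\Z\delta$. The orthogonal projection $y\in\Pi_\Q$ of $\delta$ spans a ray close to that of $\kappa$, so we may assume that $y$ is ample on $M_t$.

\emph{Step 2: The facet.} By Lemma~\ref{lem:chern}, a primitive class $z=k\delta+p\in\NS(M_t)$ of divisibility two, with $p\in\Pi$, is congruent to $\theta$ modulo two. So $k$ is even. In particular, $\delta$ has divisibility one.

Put $a=q(y)=q(y,\delta)$ and $x=y+\frac a2\delta$. Then $x$ lies in the positive cone and $q(x,\delta)=0$. By (H2), it suffices to show that a wall class $z=k\delta+p$ with $q(z,y)>0$ and $q(z,x)\le0$ equals $\delta$.

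Write $n=-q(p,\delta)=-q(p,y)$. We have $q(z,x)=-(1+\frac a2)n$ and $q(z,y)=ka-n$. Thus $0\le n<ka$ and $k\ge1$. The Hodge index theorem gives $q(p)\le n^2/a\le kn$. Hence
\[
 q(z)=-2k^2-2kn+q(p)\le-2k^2-kn.
\]
If $q(z)=-2$, then $k=1$, $n=0$ and $q(p)=0$, so $p=0$. If $q(z)=-10$ and $z$ has divisibility two, then $k$ and $n=-q(z,\delta)-2k$ are even. This forces $k=2$, $n=0$ and $q(p)=-2$. Then $p$ is a wall class orthogonal to the ample class $y$, a contradiction.
\end{proof}

\section{Comparison of Mukai families}\label{sec:compare}

A \emph{deformation} of a Mukai family over a smooth pointed variety $(T,0)$ consists of a family of K3 categories, a smooth projective morphism $\mathcal M\to T$, and a perfect complex whose fibers over $T$ are Mukai families, the fiber at $0$ being the given one. The proof of Lemma~\ref{lem:local} works relative to $T$. So the bundles $\wW$ form a vector bundle on the blowup of the relative diagonal.

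\begin{dfn}
A Mukai family is \emph{mobile} if it has a deformation whose classifying map is a submersion $(T,0)\to\Def(M,\Pi)$, for some $\Pi\subset\NS(M)$ of rank at most $4$.
\end{dfn}

The Debarre--Voisin family is mobile, with $\Pi=\Z h$. Indeed, its construction works over the space of trivectors with smooth $X$, and this space is versal for $(M,h)$ by \cite[Lemma~4.6]{DV10}.

\begin{thm}\label{thm:compare}
Let $(\cA,M,\cE)$ and $(\cA',M,\cE')$ be mobile Mukai families. There is an equivalence $\cA\simeq\cA'$ taking $\cE$ to $\cE'\otimes L_0$ for some line bundle $L_0$ on $M$.
\end{thm}

\begin{proof}
\emph{Step 1: A nonzero morphism.} Let $\Pi$ be the saturation of the sum of the two lattices given by mobility. It contains an ample class, and it contains $\theta$ and $\theta'$, since these classes remain algebraic in the respective deformations. Using holomorphic sections of the classifying maps, pull both deformations back to a small ball in $\Def(M,\Pi)$. There they have the same underlying family of fourfolds. By Lemma~\ref{lem:chern}, $(\theta-\theta')/2$ is integral, so it is the class of a line bundle on this family. After twisting $\cE'$ by it, we have $\theta=\theta'$.

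By Lemmas~\ref{lem:density} and \ref{lem:facet}, $M_t$ contains a conic divisor for a sequence of points $t$ tending to the origin. For these points, $\wW_t\simeq\wW'_t$ by Proposition~\ref{prop:conic-unique}. Semicontinuity gives a nonzero morphism $f\colon\wW\to\wW'$ on the central fiber.

\emph{Step 2: The morphism is invertible.} This step is close to Markman's stability theorem \cite{Mar16}. Let $f$ vanish to order $n\ge0$ along the exceptional divisor. Its leading term is a nonzero section of $\mathcal End(\mathcal N)\otimes\cO(n)$ on $\PP(T_M)$. Equivalently, it is a section of the bundle on $M$ associated with $T_M$ and the $\mathrm{Sp}_4$-representation $H^0(\PP^3,\mathcal End(\mathcal N)(n))$. By Bochner's principle this section is parallel. Since the holonomy group is Zariski dense in $\mathrm{Sp}_4$, it comes from an invariant section on $\PP^3$.

The stabilizer of a point of $\PP^3$ contains $\mathbb G_m\times\mathrm{SL}_2$. The first factor scales the fiber of $\cO(1)$ and acts trivially on that of $\mathcal N$. The second acts on the fiber of $\mathcal N$ by the standard representation. So $n=0$, and $f$ is a nonzero scalar along the exceptional divisor. Since $\det\wW\simeq\det\wW'$, the determinant of $f$ is a nonzero constant.

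Proposition~\ref{prop:reconstruct} now gives the equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Debarre--Voisin family is a mobile Mukai family. Part (1) is Proposition~\ref{prop:square}, part (2) is Proposition~\ref{prop:P1}, and part (3) is Theorem~\ref{thm:compare}.
\end{proof}

\section{Lifting Hodge isometries}\label{sec:torelli}

\subsection{Constructing mobile families}

Let $\cA'$ be a K3 category. A \emph{pair} in $\wH(\cA',\Z)$ consists of Hodge classes $v',s'$ with Gram matrix $\left(\begin{smallmatrix}2&1\\1&6\end{smallmatrix}\right)$. Put $u'=2s'-v'$. The pair is \emph{admissible} if no wall class of $v'^\perp$ is orthogonal to $u'$. A Mukai family \emph{realizes} the pair if it has class $v'$ and one of $\pm\Theta'(u')$ is ample.

\begin{lem}\label{lem:realize}
Consider a family of K3 categories over a smooth pointed variety $(T,0)$, together with a flat family of pairs. Assume that the central fiber is equivalent to a classical K3 category and that the central pair is admissible. Then that pair is realized by a Mukai family. Over an \'etale neighborhood of $0$, this family has a deformation realizing the pairs in all fibers.
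\end{lem}

\begin{proof}
By (S1), $\langle v',u'\rangle$ is the charge plane of a stability condition on the central fiber. Let $\tau$ be a nearby $v'$-generic one, and put $M'=M_\tau(v')$. By (S2), there is a simple object $J$ of class $s'$. Since $(v',s')=1$, the moduli space $M'$ has a universal family. It is a Mukai family by stability and (S2). It realizes the pair by (S2) and (H2), because $u'$ lies on no wall.

By Theorem~\ref{thm:perry}, after an \'etale base change we can extend over $T$ both $J$ and one member $E$ of the family. The determinant of the morphism complex to $J$ has weight $\pm1$ on the gerbe over $\mathfrak M(v')$, so $\mathfrak M(v')$ has a universal family. The determinants of the morphism complexes to $J$ and $E$ give a line bundle on $\mathfrak M(v')$ which is ample on $M'$, of class $\pm\Theta'(u')$.

Now $M'$ is open in the central fiber of the smooth morphism $\mathfrak M(v')\to T$. We thus obtain a smooth polarized formal deformation of $M'$, together with its family. It algebraizes over $\widehat\cO_{T,0}$ by Grothendieck's existence theorem and its version for complexes \cite[Proposition~3.6.1]{Lie06}. Artin approximation yields a smooth projective family and a perfect complex over an \'etale neighborhood of $0$, with the given central fiber.

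It remains to shrink this neighborhood. Membership in the K3 category and ampleness are open conditions. Condition (M2) persists because $\Theta'$ is a morphism of variations of Hodge structure. For (M1), semicontinuity reduces us to a neighborhood of a point of the central diagonal. There the relative complex is $\cO\xrightarrow a\cO^4\xrightarrow b\cO$. By Lemma~\ref{lem:local}, the zero scheme of $a$ is smooth over $T$ of relative dimension four. It contains the relative diagonal, so it equals it locally. This is (M1).
\end{proof}

From here on, $X,M,v,s$ are again the Debarre--Voisin data of Theorem~\ref{thm:akazawa}.

\begin{lem}\label{lem:lift}
Let $\varphi\colon\wH(\Ku(X),\Z)\to\wH(\cA',\Z)$ be a Hodge isometry. The pair $(\varphi v,\varphi s)$ is admissible. If it is realized by a mobile Mukai family, then $\varphi$ or $\varphi\circ\rho_v$ is induced by an equivalence.
\end{lem}

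\begin{proof}
Admissibility follows from (H2), since $\Theta(2s-v)=h$ is ample. Let $M'$ be the base of the realizing family. One of $\pm\Theta'\varphi\Theta^{-1}$ takes $h$ to an ample class. By (H1), we can identify $M'$ with $M$ so that $\Theta'\varphi=\pm\Theta$ on $v^\perp$. Theorem~\ref{thm:compare} gives an equivalence $F$ with $F_*v=\varphi v$ and $\Theta'F_*=\Theta$ on $v^\perp$. So $F_*$ equals $\varphi$ or $-\varphi\circ\rho_v$. In the second case, replace $F$ by $F[1]$.
\end{proof}

\subsection{Proofs of the Torelli theorems}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
A classical K3 category belongs to an algebraic family over a smooth base whose period map is a submersion onto the period domain of $N_0^\perp$. Here $N_0$ is a lattice of Hodge classes, of rank three for polarized twisted K3 surfaces and of rank two for the fourfolds. This is the local Torelli theorem for K3 surfaces and cubics, and \cite[Section~4]{DIM15} for Gushel--Mukai fourfolds.

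Let $T$ be the component, through the given point, of the space of members of this family equipped with a pair. It is an algebraic variety by \cite{CDK95}. It is smooth, and its period map is a submersion onto the period domain of $N^\perp$, where $N=N_0+\Z\varphi v+\Z\varphi s$. Lemma~\ref{lem:realize} provides a Mukai family realizing $(\varphi v,\varphi s)$, with a deformation over an \'etale neighborhood in $T$. By (M2) and the local Torelli theorem for hyperk\"ahler manifolds, this family is mobile, with $\Pi=\Theta'(N\cap(\varphi v)^\perp)$ of rank at most $4$. Apply Lemma~\ref{lem:lift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DVDV}]
Let $T$ be the space of trivectors with smooth $X'$, equipped with a pair in $\wH(\Ku(X'),\Z)$. As in the preceding proof, now using \cite[Lemma~4.6]{DV10} and Theorem~\ref{thm:akazawa}, it is a countable disjoint union of smooth varieties. Admissibility is an open condition in the analytic topology. Call a point of $T$ \emph{regular} if its pair is realized by a mobile Mukai family. Let $\Sigma$ be the set of classes of Mukai lattices at admissible points which are not regular. By Lemma~\ref{lem:lift}, the lifting statement holds outside $\Sigma$.

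Suppose that the Mukai lattice at an admissible point contains a nonzero isotropic Hodge class. By Theorem~\ref{thm:torelli}, $\Ku(X')$ is then the derived category of a twisted K3 surface. Lemma~\ref{lem:realize} gives a deformation over an \'etale neighborhood, and all its fibers are mobile, with $\Pi$ of rank at most $3$. So the point has a Zariski neighborhood of regular points.

Let $Z$ be the complement of the Zariski interior of the regular locus, and let $Z_0$ be an irreducible component of $Z$ containing an admissible point. We claim that the period is locally constant on $Z_0$. If not, there is a disc of admissible points in $Z_0$ on which the period is nonconstant. The real isotropic vectors of type $(1,1)$ at its center span the real $(1,1)$-space. So one of them pairs with the period to a function which vanishes at the center, but not identically. Approximate this vector by a rational isotropic one. By Hurwitz's theorem, the disc contains a point with a nonzero isotropic Hodge class. This contradicts the preceding paragraph. Since $Z$ has countably many components, $\Sigma$ is countable.

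We have seen that the lattice of Hodge classes of a member of $\Sigma$ is anisotropic. It has exactly two positive directions, so its rank is at most four by Meyer's theorem. If the rank is two, the lattice is generated by the Debarre--Voisin pair of $X'$, whose discriminant $11$ is squarefree. Its vector of square two is then unique up to sign, and so is the orthogonal vector of square $22$. Every pair is therefore realized by the Debarre--Voisin family of $X'$ or by its shift. Hence the rank is $3$ or $4$.
\end{proof}

\end{document}
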